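\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,bm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oQ}{\overline{Q}}

\title[The exact minimum number of triangles: a short proof]{The exact minimum number of triangles for every order and size: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Overview.} The Erd\H{o}s--Rademacher problem asks how few triangles a graph with $n$ vertices and $e$ edges can contain. Liu, Pikhurko and Staden~\cite{LPS} found the exact answer, with all extremal graphs, when $n$ is large and the edge density stays away from~$1$. Their long proof starts from Razborov's asymptotic solution~\cite{Raz}, its stability version~\cite{PR}, and an exact theorem of Lov\'asz and Simonovits~\cite{LS83}.

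The proof given here needs none of these results. We locate a vertex set that is as sparse as possible in a suitable sense, count its triangles by induction, and put the other vertices back one at a time. There are no error terms, so the argument applies to all $n$ and $e$.

\medskip
\noindent\textbf{Abstract.} We give a short, elementary proof of the theorem of Liu, Pikhurko and Staden on the minimum number of triangles in a graph of given order and size, including the description of the extremal graphs. The proof needs no assumption on the order or the density. It therefore also establishes their conjecture that the result holds for all pairs $(n,e)$, and with it the triangle case of the Lov\'asz--Simonovits conjecture.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 05C35

\tableofcontents

\section{Introduction}

Call a graph with $n$ vertices and $e$ edges an \emph{$(n,e)$-graph}, and let $g_3(n,e)$ be the least number of triangles in such a graph. Write $K[a_1,\dots,a_k]$ for the complete $k$-partite graph with parts of sizes $a_1,\dots,a_k$. The \emph{Tur\'an graph} $T_k(n)$ is the one on $n$ vertices whose parts are as equal as possible. Its number of edges, $t_k(n)$, is the largest among $k$-partite graphs of order~$n$.

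By Mantel's theorem~\cite{Man}, $T_2(n)$ is the only triangle-free graph of order $n$ with at least $t_2(n)$ edges. Rademacher (see~\cite{E55}) found $g_3(n,t_2(n)+1)$, and Erd\H{o}s~\cite{E55,E62} took up the question for larger~$e$. We describe the answer before reviewing what is known. The parameters and the graphs in the next two definitions are those of~\cite{LPS}, arranged in a way that suits induction.

\begin{definition}[Patterns and the function $h^*$]\label{df:pattern}
A \emph{pattern} of length $k\ge2$ is a sequence of integers $(a_1,\dots,a_k;m)$ with
\[
a_1\ge\dots\ge a_k\ge1,\qquad a_1\le a_{k-1}+1,\qquad 0\le m\le a_{k-1}-a_k+1.
\]
It is \emph{proper} if $m\le a_{k-1}-a_k$. It is a pattern \emph{for $(n,e)$} if $n=\sum_i a_i$ and $e=\sum_{i<j}a_ia_j-m$. Its \emph{value} is
\[
\sum_{h<i<j}a_ha_ia_j-m(a_1+\dots+a_{k-2}).
\]
For $1\le e\le\binom n2$, let $k=k(n,e)$ be the least integer with $t_k(n)\ge e$, and let $a_k^*$ be the least positive integer $a$ with $t_{k-1}(n-a)+a(n-a)\ge e$. Let $a_1^*\ge\dots\ge a_{k-1}^*$ be the part sizes of $T_{k-1}(n-a_k^*)$, and put $m^*:=\sum_{i<j}a_i^*a_j^*-e$. Then $(\bm a^*;m^*)$ is the unique proper pattern for $(n,e)$, by Lemma~\ref{lm:patterns} below. Its value is denoted by $h^*(n,e)$.
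\end{definition}

The \emph{join} $F\vee B$ consists of disjoint copies of $F$ and $B$ and all edges between them.

\begin{definition}[Family $\cH^*(n,e)$]\label{df:types}
A pattern $(a_1,\dots,a_k;m)$ gives rise to graphs of three types.
\begin{description}
\item[Type 0] This type occurs only when $a_k=1$. Add to $K[a_1,\dots,a_{k-2},a_{k-1}+1]$ a triangle-free set of $a_{k-1}-m$ edges, each inside a part of size $a_{k-1}+1$.
\item[Type 1] Take $K[a_1,\dots,a_{k-2}]\vee B$, where $B$ is triangle-free and has $a_{k-1}+a_k$ vertices and $a_{k-1}a_k-m$ edges.
\item[Type 2] Let $A_1,\dots,A_k$ be the parts of $K[a_1,\dots,a_k]$. Delete $m$ edges, each between $A_k$ and a part $A_i$ with $i<k$ and $a_i=a_{k-1}$, so that no vertex of $A_k$ loses edges to two different parts.
\end{description}
Let $\cH^*(n,e)$ consist of all graphs arising from patterns of length $k(n,e)$ for $(n,e)$.
\end{definition}

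This family is called $\cH_0^*(n,e)\cup\cH_2^*(n,e)$ in~\cite{LPS}; see the end of Section~\ref{sec:patterns}.

After the bounds of Goodman~\cite{Goo} and Bollob\'as~\cite{Bol}, the asymptotic value of $g_3(n,e)$ was found by Fisher~\cite{Fis} (see also~\cite{GS}) for edge densities up to $2/3$, and by Razborov~\cite{Raz} for all densities. Nikiforov~\cite{Nik} and Reiher~\cite{Rei} gave other proofs and treated larger cliques. Pikhurko and Razborov~\cite{PR} described the graphs that are nearly extremal.

On the exact side, Lov\'asz and Simonovits~\cite{LS76,LS83} considered the least number $h(n,e)$ of triangles in an $(n,e)$-graph of one of two kinds, where $k=k(n,e)$. A graph of the first kind is the join of a complete $(k-2)$-partite graph and a triangle-free graph. A graph of the second kind is $k$-partite, its $k-1$ largest parts are pairwise complete, and each remaining vertex is complete to all but at most one of these parts. They conjectured that $g_3(n,e)=h(n,e)$ for large $n$, and proved this when $k$ is fixed and $(e-t_{k-1}(n))/n^2$ is small enough. The closest earlier result to ours is the following.

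\begin{theorem}[Liu, Pikhurko and Staden~\cite{LPS}]\label{th:LPS}
Given $\varepsilon>0$, let $n$ be sufficiently large and let $1\le e\le\binom n2-\varepsilon n^2$. Then $g_3(n,e)=h(n,e)=h^*(n,e)$, and the $(n,e)$-graphs attaining this minimum are exactly those in $\cH^*(n,e)$.
\end{theorem}

It is conjectured in~\cite{LPS} that the restrictions on $n$ and $e$ are unnecessary. We prove the theorem in this stronger form.

\begin{theorem}\label{th:main}
For all integers $n$ and $e$ with $1\le e\le\binom n2$, every $(n,e)$-graph $G$ has at least $h^*(n,e)$ triangles, with equality if and only if $G\in\cH^*(n,e)$.
\end{theorem}

Graphs of type~1 are of the first kind above, so $g_3(n,e)\le h(n,e)\le h^*(n,e)$. Hence Theorem~\ref{th:main} implies Theorem~\ref{th:LPS}. Of the results cited in this paper, the proof uses only Mantel's theorem.

\subsection{Organisation of the paper}
Section~\ref{sec:notation} fixes notation. Section~\ref{sec:sketch} explains the idea and its origins. Section~\ref{sec:tools} records simple facts about patterns and introduces two counting functions. The induction is set up in Section~\ref{sec:initial}, and its two cases occupy Sections~\ref{sec:integral} and~\ref{sec:fractional}. We close with remarks in Section~\ref{sec:remarks}.

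\section{Notation}\label{sec:notation}

For a graph $X$, we write $|X|$, $e(X)$ and $K_3(X)$ for its numbers of vertices, edges and triangles, $E(X)$ for its edge set, and $N_X(v)$ for the neighbourhood of a vertex~$v$. A set of vertices is identified with the subgraph that it induces. Note that $K[z]$ is the edgeless graph on $z$ vertices. A pattern \emph{for $X$} is a pattern for $(|X|,e(X))$.

\section{Sketch of the proof of Theorem~\ref{th:main}}\label{sec:sketch}

Take $k=3$, and for a vertex set $S$ of $G$ and a real number $x$ put
\[
Q_x(S):=e(S)-x(|S|-x),\qquad P_x(S):=K_3(S)-xQ_x(S).
\]
The inequality $P_x(G)\ge0$ reads $K_3(G)\ge x(e-x(n-x))$. The right-hand side is the number of triangles in an $(n,e)$-graph that is the join of $K[x]$ and a triangle-free graph. So we want $P_x(G)\ge0$ for an integer $x$ that is not too small.

Adding a vertex with neighbourhood $N$ to $S$ increases $P_x(S)$ by exactly $Q_x(N)$. Let $x$ be the largest real number such that $Q_x(I)=0$ for some set~$I$. If $G$ has few triangles, then averaging over neighbourhoods shows that $x$ exists and is large enough. Now $Q_x\ge0$ on all sets, so $P_x$ is monotone under inclusion, and
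\[
P_x(G)\ge P_x(I)=K_3(I)\ge0.
\]

If $x$ is an integer, this is the required bound (the \emph{integral case}). If $M<x<M+1$ for an integer $M$ (the \emph{fractional case}), we instead interpolate linearly between $Q_M$ and $Q_{M+1}$, and choose $I$ in the same way. By adding just one or two vertices to $I$, we show that every edge outside $I$ forms a triangle with more than $M$ vertices of~$I$. A direct count then gives $P_M(G)\ge0$ or $P_{M+1}(G)\ge0$, depending on how many vertices lie outside~$I$.

For general $k$, the graph $K[M]$ is replaced by $T_{k-2}(M)$, and the inequality $K_3(I)\ge0$ by the theorem for $k-1$. The extremal graphs are read off from the cases of equality.

Several ingredients have precedents. A vertex-deletion recurrence, combined with an extreme root taken over all induced subgraphs, is a standard device for clique and independence polynomials; see~\cite{She,FS,SS,Csi}. Fisher~\cite{Fis} applied the clique polynomial to the triangle problem. Induction on $k$ appears in Razborov's proof~\cite{Raz}. The quantity $Q_x(N_G(v))$ corresponds to the first-order condition on vertices used there, and to the function $f$ in~\cite[Section~6]{LPS}.

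\section{Extremal families and preliminary tools}\label{sec:tools}

\subsection{Patterns}\label{sec:patterns}
In this subsection $1\le e\le\binom n2$, and $k$, $\bm a^*$, $m^*$ are as in Definition~\ref{df:pattern}. The two lemmas are routine, and similar observations are made in~\cite{LPS}. We use the identity
\begin{equation}\label{eq:join}
K_3(F\vee B)=K_3(F)+e(F)|B|+|F|e(B)+K_3(B).
\end{equation}
It shows that the number of triangles in a graph of type~1 is the value of its pattern.

\begin{lemma}\label{lm:patterns}
The only proper pattern for $(n,e)$ is $(\bm a^*;m^*)$, and every pattern for $(n,e)$ has value $h^*(n,e)$. There is another pattern of length $k$ for $(n,e)$ if and only if $m^*=0$ and $a_1^*\ge a_k^*+2$, in which case it is
\begin{equation}\label{eq:second}
(a_2^*,\dots,a_{k-1}^*,\,a_1^*-1,\,a_k^*+1;\ a_1^*-a_k^*-1).
\end{equation}
\end{lemma}

\begin{proof}
A vector $\bm a=(a_1,\dots,a_\ell)$ with sum $n$ that occurs in a pattern is determined by the pair $(\ell,a_\ell)$, where $2\le\ell\le n$ and $1\le a_\ell\le n/\ell$. List these vectors in the lexicographic order of the pairs, and put the vector $(n)$ first. The last vector of length $\ell$ gives $T_\ell(n)$. The predecessor of $\bm a$ is obtained by replacing $(a_{\ell-1},a_\ell)$ with $(a_{\ell-1}+1,a_\ell-1)$, sorting, and dropping any zero. Its complete partite graph has $a_{\ell-1}-a_\ell+1>0$ fewer edges than $K[\bm a]$.

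Thus a pattern for $(n,e)$ is proper exactly when its vector is the first in the list to give at least $e$ edges, and this vector is $\bm a^*$. An improper pattern occurs exactly when $m^*=0$ and $\bm a^*$ has a successor, which is then its vector. The graph $K[\bm a^*]$ is of type~1 for both patterns, so their values agree. Finally, $\bm a^*$ has a successor of length $k$ exactly when $K[\bm a^*]\ne T_k(n)$, that is, when $a_1^*\ge a_k^*+2$. This gives~\eqref{eq:second}.
\end{proof}

\begin{lemma}\label{lm:family}
The following statements hold.
\begin{itemize}
\item[(i)] The family $\cH^*(n,e)$ is non-empty and consists of $(n,e)$-graphs with $h^*(n,e)$ triangles.
\item[(ii)] Let $m^*=0$, and let $A_1,\dots,A_k$ be the parts of $K[\bm a^*]$. The members of $\cH^*(n,e)$ of type~1 are exactly the graphs obtained from $K[\bm a^*]$ by replacing the subgraph on $A_i\cup A_k$, for some $i<k$, with a triangle-free graph having $a_i^*a_k^*$ edges.
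\item[(iii)] Let $m^*=0$. If $a_1^*=a_{k-1}^*$, then all members of $\cH^*(n,e)$ are of type~1. If $a_1^*\le a_k^*+1$, then the only member is $T_k(n)$.
\item[(iv)] Let $X$ be of type $j$ for a pattern $(\dots,x,y;m)$, and let $c\in\{x,x+1\}$. Then $X\vee K[c]$ is of type $j$ for the pattern obtained by inserting the entry~$c$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Graphs of type~1 exist because $m\le a_{k-1}a_k$, and we have counted their triangles. In type~0 each added edge creates $a_1+\dots+a_{k-2}$ triangles, and in type~2 each deleted edge destroys that many. No triangle contains two added or two deleted edges. So the numbers of edges and triangles are the same as in type~1.

(ii) Replacements with $a_i^*=a_{k-1}^*$ give type~1 for the proper pattern. Those with $a_i^*=a_1^*\ge a_k^*+2$ give type~1 for~\eqref{eq:second}. In any other case $a_i^*\le a_k^*+1$, and by Mantel's theorem the result is isomorphic to $K[\bm a^*]$.

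(iii) A graph of type~0 is of type~1 if its added edges lie in a single part. A graph of type~2 is of type~1 if its deleted edges meet at most one of $A_1,\dots,A_{k-1}$. Also, type~0 arises only from the proper pattern, while type~2 for that pattern is just $K[\bm a^*]$.

If $a_1^*=a_{k-1}^*$, then only one part is eligible in type~0, and only one is eligible in type~2 for~\eqref{eq:second}. This proves the first claim. If $a_1^*\le a_k^*+1$, then~\eqref{eq:second} does not occur. In type~0, either $a_{k-1}^*=1$ and one edge is added, or $a_1^*=a_{k-1}^*=2$. So again all members are of type~1, and Mantel's theorem identifies them with $T_k(n)$.

(iv) The new pattern also ends in $(x,y;m)$, so this is immediate from Definition~\ref{df:types}.
\end{proof}

By Lemmas~\ref{lm:patterns} and~\ref{lm:family}(ii), the family $\cH_1^*(n,e)$ of~\cite{LPS} consists of our graphs of type~1. Their $\cH_0^*(n,e)$ consists of those of types~0 and~1. Their $\cH_2^*(n,e)$ consists of those of type~2 and the $k$-partite ones of type~1. Hence $\cH^*(n,e)=\cH_0^*(n,e)\cup\cH_2^*(n,e)$.

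\subsection{Two counting functions}
Fix an integer $r\ge1$. For an integer $M\ge r$ and a graph $X$, define
\begin{align*}
Q_M(X)&:=e(X)-t_r(M)-M(|X|-M),\\
P_M(X)&:=K_3(X)-K_3(T_r(M))-t_r(M)(|X|-M)-MQ_M(X).
\end{align*}
By~\eqref{eq:join}, every graph $B$ satisfies
\begin{equation}\label{eq:model}
Q_M(T_r(M)\vee B)=e(B),\qquad P_M(T_r(M)\vee B)=K_3(B).
\end{equation}
If $X+w$ is obtained from $X$ by adding a vertex $w$ with neighbourhood $N$, then it has $|N|$ more edges and $e(N)$ more triangles than $X$. Therefore
\begin{equation}\label{eq:rec}
Q_M(X+w)=Q_M(X)+|N|-M,\qquad P_M(X+w)=P_M(X)+Q_M(N).
\end{equation}
More generally, partition the vertices of $X$ into sets $I$ and $A$, and put $N_w:=N_X(w)\cap I$ for $w\in A$. Adding to $I$ first the vertices of $A$ and then the edges inside $A$, we obtain
\begin{equation}\label{eq:expand}
P_M(X)=P_M(I)+\sum_{w\in A}Q_M(N_w)+\sum_{ww'\in E(A)}\bigl(|N_w\cap N_{w'}|-M\bigr)+K_3(A).
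\end{equation}

\begin{lemma}\label{lm:step}
Let $b:=\lfloor M/r\rfloor$ and $z:=|X|-M$. Then
\begin{align}
Q_{M+1}(X)-Q_M(X)&=b+1-z,\label{eq:Qstep}\\
P_M(X)+bQ_M(X)&=P_{M+1}(X)+(b+1)Q_{M+1}(X).\label{eq:Pstep}
\end{align}
\end{lemma}

\begin{proof}
Put $L:=M-b$. The graph $T_r(M+1)$ arises from $T_r(M)$ by adding a vertex whose $L$ neighbours span $t_r(M)-bL$ edges. So the left-hand side of~\eqref{eq:Qstep} is $-L-(M+1)(z-1)+Mz=b+1-z$. The two sides of~\eqref{eq:Pstep} are
\begin{gather*}
K_3(X)-K_3(T_r(M))-t_r(M)z-LQ_M(X)\quad\text{and}\\
K_3(X)-K_3(T_r(M+1))-t_r(M+1)(z-1)-LQ_{M+1}(X).
\end{gather*}
Their difference is $(t_r(M)-bL)+(L(z-1)-t_r(M))+L(b+1-z)=0$.
\end{proof}

\section{Initial steps in the proof of Theorem~\ref{th:main}}\label{sec:initial}

We use induction on $k=k(n,e)$, for all $n$ and $e$ at once. If $k=2$, then $h^*(n,e)=0$ and every triangle-free $(n,e)$-graph is of type~1. So let $k\ge3$, put $r:=k-2$, and write $(a_1,\dots,a_k;m)$ for the proper pattern for $(n,e)$. Fix an $(n,e)$-graph $G$ on a vertex set $V$ with
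\[
K_3(G)\le h^*(n,e).
\]
By Lemma~\ref{lm:family}(i), it suffices to show that $G\in\cH^*(n,e)$.

\subsection{Choosing $M$}
Put
\[
M_0:=a_2+\dots+a_{k-1},\qquad M_1:=a_1+\dots+a_{k-2},
\]
so that $r\le M_0\le M_1\le M_0+1$. Since $T_r(M)\vee K[n-M]$ is $(k-1)$-partite and $e>t_{k-1}(n)$, we have
\begin{equation}\label{eq:QG}
Q_M(G)>0\qquad\text{for }r\le M\le n.
\end{equation}

\begin{lemma}\label{lm:upper}
We have $P_M(G)\le0$ for every integer $M\ge M_0$. If equality holds, then $K_3(G)=h^*(n,e)$, and either $M=M_1$, or $M=M_0$ and $m=0$.
\end{lemma}

\begin{proof}
Let $M\in\{M_0,M_1\}$. Then $P_M(K[\bm a])=0$ by~\eqref{eq:model}. The graph $K[\bm a]$ has $e+m$ edges and $h^*(n,e)+mM_1$ triangles, so
\[
P_M(G)=K_3(G)-h^*(n,e)-m(M_1-M).
\]
It remains to show that $P_M(G)>P_{M+1}(G)$ for all $M\ge M_1$. Put $b:=\lfloor M/r\rfloor$ and $\varphi(y):=t_{k-1}(y)+y(n-y)$. By Lemma~\ref{lm:step} and the identity $t_{k-1}(M+b+1)=t_r(M)+M(b+1)$,
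\[
P_M(G)-P_{M+1}(G)=Q_M(G)-(b+1)(n-M-b-1)=e-\varphi(M+b+1).
\]
Now $\varphi(n-a_k)=e+m$, and for integers $y\ge n-a_k$ we have
\[
\varphi(y+1)-\varphi(y)=n-y-1-\lfloor y/(k-1)\rfloor\le a_k-1-a_{k-1}<-m.
\]
As $M+b\ge M_1+a_{k-1}=n-a_k$, it follows that $\varphi(M+b+1)<e$.
\end{proof}

\begin{lemma}\label{lm:M}
There is an integer $M$ with $M_0\le M<n$ such that
\[
\min_{S\subseteq V}Q_M(S)\le0<\min_{S\subseteq V}Q_{M+1}(S).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:rec}, the function $Q_n$ decreases whenever a vertex is added to a subset of~$V$. Its minimum is therefore $Q_n(G)>0$. So it is enough to find a set $S$ with $Q_{M_0}(S)\le0$.

For any graph $X$ of order $n$,
\[
\Sigma(X):=\sum_{v}Q_{M_0}(N_X(v))=3K_3(X)-2M_0e(X)+n\bigl(M_0^2-t_r(M_0)\bigr).
\]
In $K[\bm a]$, the neighbourhood of a vertex in the $j$th part is obtained by deleting that part. By~\eqref{eq:model} and~\eqref{eq:rec}, this vertex contributes
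\[
a_1a_k-a_j(n-a_j-M_0)=(a_1-a_j)(a_k-a_j)\le0
\]
to $\Sigma(K[\bm a])$. Hence $\Sigma(G)\le\Sigma(K[\bm a])-3mM_1+2mM_0\le0$, and some neighbourhood in $G$ can serve as~$S$.
\end{proof}

\subsection{The induction hypothesis}
From now on, fix $M$ as in Lemma~\ref{lm:M}. Let $b_1\ge\dots\ge b_r$ be the part sizes of $T_r(M)$, and put $b:=b_r$ and $L:=M-b$. Let $\tau(X)$ be the common value of the two sides of~\eqref{eq:Pstep}, that is,
\begin{equation}\label{eq:tau}
\tau(X):=K_3(X)-K_3(T_r(M))-t_r(M)(|X|-M)-LQ_M(X).
\end{equation}

\begin{lemma}\label{lm:IH}
Let $X$ be any graph with $|X|=M+z$ and $Q_M(X)=-p$.
\begin{itemize}
\item[(i)] If $1\le z\le b$ and $0\le p\le b+1-z$, then $(b_1,\dots,b_r,z;p)$ is a pattern for $X$ and $\tau(X)\ge0$. If this pattern is proper and $\tau(X)=0$, then $X\in\cH^*(|X|,e(X))$.
\item[(ii)] If $z=p=0$, then $\tau(X)\ge0$, with equality only if $X\cong T_r(M)$.
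\end{itemize}
\end{lemma}

\begin{proof}
In (i), the sequence is a pattern of length $k-1$ for $X$, and by~\eqref{eq:tau} its value is $K_3(X)-\tau(X)$. If $e(X)=0$, then $r=1$, the pattern is improper and its value is~$0$. Otherwise apply Lemma~\ref{lm:patterns} and the induction hypothesis.

In (ii), $X$ has the order and size of $T_r(M)$, and $\tau(X)=K_3(X)-K_3(T_r(M))$. The claim is trivial for $r=1$. For $r\ge2$ it follows from the induction hypothesis and Lemma~\ref{lm:family}(iii).
\end{proof}

\section{The integral case}\label{sec:integral}

Suppose that $\min_{S\subseteq V}Q_M(S)=0$. Let $I$ be minimal under inclusion with $Q_M(I)=0$. Put $z:=|I|-M$, $A:=V\setminus I$, and $N_w:=N_G(w)\cap I$ for $w\in A$.

The set $A$ is non-empty by~\eqref{eq:QG}. Adding a vertex to $I$ cannot decrease $Q_M$, so $z\ge0$ by~\eqref{eq:rec}. Since $Q_{M+1}(I)>0$, we have $z\le b$ by~\eqref{eq:Qstep}. By~\eqref{eq:rec}, the function $P_M$ is non-decreasing on subsets of $V$. Thus Lemmas~\ref{lm:IH} and~\ref{lm:upper} give, for every $w\in A$,
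\[
0\le\tau(I)=P_M(I)\le P_M(I\cup\{w\})\le P_M(G)\le0.
\]
So equality holds throughout, and $K_3(G)=h^*(n,e)$.

It remains to identify $G$. For each $w\in A$ we have $Q_M(N_w)=0$, so $N_w=I$ by minimality. Thus $G=I\vee A$, and~\eqref{eq:expand} becomes
\begin{equation}\label{eq:intzero}
z\,e(A)+K_3(A)=0.
\end{equation}
By Lemma~\ref{lm:upper}, the numbers $b_1,\dots,b_r$ are $a_1,\dots,a_{k-1}$ with one entry $a_i$ left out, where either $i=k-1$, or $i=1$ and $m=0$. Hence $n-M=a_i+a_k$ and $Q_M(G)=a_ia_k-m$.

\medskip
\noindent\textbf{Case 1.} \emph{$z=0$.}

Here $I\cong T_r(M)$ by Lemma~\ref{lm:IH}(ii), and $A$ is triangle-free with $a_ia_k-m$ edges. So $G$ is of type~1, by definition if $i=k-1$ and by Lemma~\ref{lm:family}(ii) otherwise.

\medskip
\noindent\textbf{Case 2.} \emph{$z\ge1$.}

Now $A$ is independent by~\eqref{eq:intzero}, so $z+|A|=a_i+a_k$ and $z|A|=Q_M(G)=a_ia_k-m$. Two integers with sum $a_i+a_k$ have product at least $a_ia_k$ or at most
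\[
(a_i+1)(a_k-1)=a_ia_k-(a_i-a_k+1).
\]
As $0\le m\le a_i-a_k$, we conclude that $m=0$ and $\{z,|A|\}=\{a_i,a_k\}$.

By Lemma~\ref{lm:IH}(i), $I$ lies in $\cH^*(|I|,e(I))$ and has the proper pattern $(b_1,\dots,b_r,z;0)$. If $z=a_i$, then $I$ is a Tur\'an graph by Lemma~\ref{lm:family}(iii), so $G\cong K[\bm a]$. Suppose that $z=a_k$ and $|A|=a_i$. If $I$ is of type~1, then so is $G$, by Lemma~\ref{lm:family}(ii). Otherwise $b_1=b+1$ by Lemma~\ref{lm:family}(iii), and hence $a_i\in\{b,b+1\}$. By Lemma~\ref{lm:patterns}, the penultimate part size in a pattern of length $k-1$ for $I$ is $b_r$ or $b_1-1$, and both equal~$b$. So Lemma~\ref{lm:family}(iv) gives $G\in\cH^*(n,e)$. This completes the integral case.

\section{The fractional case}\label{sec:fractional}

Suppose now that $\min_{S\subseteq V}Q_M(S)<0$. By continuity, there is $\theta\in(0,1)$ such that
\[
\oQ:=(1-\theta)Q_M+\theta Q_{M+1}
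\]
has minimum $0$ over the subsets of $V$. Put $\oP:=(1-\theta)P_M+\theta P_{M+1}$. The identities~\eqref{eq:rec} and~\eqref{eq:expand} hold with $\oQ$, $\oP$ and $M+\theta$ in place of $Q_M$, $P_M$ and~$M$. So $\oP$ is non-decreasing on subsets of $V$, and Lemma~\ref{lm:upper} gives
\begin{equation}\label{eq:nonpos}
\oP(S)\le\oP(G)\le0\qquad\text{for all }S\subseteq V.
\end{equation}

\subsection{The structure around a minimising set}
Fix $I\subseteq V$ with $\oQ(I)=0$, and put
\[
A:=V\setminus I,\quad z:=|I|-M,\quad p:=-Q_M(I),\quad q:=Q_{M+1}(I),\quad \tau:=\tau(I).
\]
We have $q>0$ and $(1-\theta)p=\theta q$, so $p$ and $q$ are positive integers. By~\eqref{eq:Qstep},
\[
s:=p+q=b+1-z\ge2,\qquad\theta=p/s.
\]
For $u\in I$, let $d(u)$ be its degree within $I$. For $w\in A$, put $N_w:=N_G(w)\cap I$ and $U_w:=I\setminus N_w$. Neither deleting nor adding a vertex decreases $\oQ(I)$. As $0<\theta<1$, this means that
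\[
d(u)\le M\quad(u\in I),\qquad |N_w|\ge M+1\quad(w\in A).
\]
The set $A$ is non-empty by~\eqref{eq:QG}, so $z\ge1$. Also $z\le b-1$ and $1\le p\le b-z$. By Lemma~\ref{lm:IH}(i), we have $\tau\ge0$, and
\[
\pi:=(b_1,\dots,b_r,z;p)
\]
is the proper pattern for $I$. From~\eqref{eq:Pstep} we get
\begin{equation}\label{eq:PI}
P_M(I)=\tau+bp,\qquad P_{M+1}(I)=\tau-(b+1)q,\qquad\oP(I)=\tau-\theta q.
\end{equation}
For $U\subseteq I$, let $\sigma(U):=e(U)+\sum_{u\in U}(M-d(u))\ge0$. Deleting $U$ from $I$ removes $M|U|-\sigma(U)$ edges, so
\begin{equation}\label{eq:sigma}
\begin{gathered}
Q_M(I\setminus U)=\sigma(U)-p,\qquad Q_{M+1}(I\setminus U)=\sigma(U)+|U|+q,\\
\oQ(I\setminus U)=\sigma(U)+\theta|U|.
\end{gathered}
\end{equation}

We first apply the induction hypothesis to two small modifications of $I$.

\begin{lemma}\label{lm:perturb}
The following statements hold.
\begin{itemize}
\item[(i)] Every edge of $I$ lies in at most $L+\tau$ triangles of $I$.
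\item[(ii)] Every set $W\subseteq I$ with $|W|=z$ satisfies $\sigma(W)\ge p-\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Obtain $X$ from $I$ by deleting an edge that lies in $c$ triangles. Then $Q_M(X)=-(p+1)$ and $p+1\le b+1-z$. By Lemma~\ref{lm:IH}(i) and~\eqref{eq:tau}, we have $0\le\tau(X)=\tau-c+L$.

(ii) Obtain $X$ from $I$ by adding a new vertex adjacent to the $M$ vertices of $I\setminus W$. Then $|X|=M+(z+1)$ and $Q_M(X)=-p$, where $z+1\le b$ and $p\le b+1-(z+1)$. By Lemma~\ref{lm:IH}(i), \eqref{eq:rec} and~\eqref{eq:sigma}, we have $0\le\tau(X)=\tau+Q_M(I\setminus W)=\tau+\sigma(W)-p$.
\end{proof}

\begin{lemma}\label{lm:indep}
The set $\bigcup_{w\in A}U_w$ is independent.
\end{lemma}

\begin{proof}
Let $u\in U_w$. Since $\theta q=pq/s\le s/4$, we see from \eqref{eq:rec} and \eqref{eq:nonpos}--\eqref{eq:sigma} that
\[
0\ge\oP(I\cup\{w\})=\tau-\theta q+\sigma(U_w)+\theta|U_w|>\tau-s/4+M-d(u).
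\]
So any two vertices $u,u'$ of the union have at least
\[
d(u)+d(u')-(M+z)>M-z+2\tau-s/2=L+2\tau+s/2-1\ge L+\tau
\]
common neighbours in $I$. By Lemma~\ref{lm:perturb}(i), they are not adjacent.
\end{proof}

\begin{lemma}\label{lm:codeg}
Every edge $ww'$ of $A$ satisfies $|N_w\cap N_{w'}|\ge M+1$.
\end{lemma}

\begin{proof}
Suppose that $|N_w\cap N_{w'}|=M-\delta$ with $\delta\ge0$. Then $U:=U_w\cup U_{w'}$ has $z+\delta$ vertices, and it is independent by Lemma~\ref{lm:indep}. Hence $\sigma$ is additive on subsets of $U$, and $M-d(u)\ge\delta$ for all $u\in U$. Take $W\subseteq U$ with $|W|=z$. By Lemma~\ref{lm:perturb}(ii),
\[
\sigma(U_w)+\sigma(U_{w'})\ge\sigma(U)\ge\sigma(W)+\delta^2\ge p-\tau+\delta.
\]
Also $|U_w|+|U_{w'}|\ge z\ge1$. Now~\eqref{eq:expand}, \eqref{eq:PI} and~\eqref{eq:sigma} give
\begin{align*}
\oP(I\cup\{w,w'\})&=\tau-\theta q+\sigma(U_w)+\sigma(U_{w'})+\theta\bigl(|U_w|+|U_{w'}|\bigr)-\delta-\theta\\
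&\ge p-\theta q=\theta p>0,
\end{align*}
contradicting~\eqref{eq:nonpos}.
\end{proof}

\subsection{Finishing the proof}
Put $m':=\sum_{w\in A}|U_w|$ and
\[
R:=\tau+\sum_{w\in A}\sigma(U_w)+\sum_{ww'\in E(A)}\bigl(|N_w\cap N_{w'}|-M-1\bigr)+K_3(A).
\]
By Lemma~\ref{lm:codeg}, every term of $R$ is non-negative. Substituting~\eqref{eq:PI} and~\eqref{eq:sigma} into~\eqref{eq:expand}, for $M$ and for $M+1$, we obtain
\begin{align}
P_M(G)&=R+e(A)+(b-|A|)\,p,\label{eq:F0}\\
P_{M+1}(G)&=R+m'+(|A|-b-1)\,q.\label{eq:F1}
\end{align}
Both quantities are at most $0$ by Lemma~\ref{lm:upper}. Since $|A|$ is an integer, one of the two right-hand sides has only non-negative terms, and these must all vanish. Therefore
\[
K_3(G)=h^*(n,e),\qquad R=0,\qquad|A|\in\{b,b+1\}.
\]

It remains to identify $G$. As $\tau=0$, Lemma~\ref{lm:IH}(i) gives $I\in\cH^*(|I|,e(I))$. Since $p>0$, Lemma~\ref{lm:patterns} shows that $I$ is of type~0, 1 or~2 for the pattern~$\pi$. If $e(A)=m'=0$, then $G=I\vee K[\,|A|\,]$ and we are done by Lemma~\ref{lm:family}(iv). By~\eqref{eq:F0} and~\eqref{eq:F1}, two possibilities are left.

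\medskip
\noindent\textbf{Case 1.} \emph{$|A|=b+1$, $m'=0$ and $1\le e(A)\le p$.}

Here $G=I\vee A$. Since $R=0$ and $A$ contains an edge, $A$ is triangle-free and $|I|=M+1$, that is, $z=1$. For a pattern whose last part size is $1$, graphs of types~1 and~2 are also of type~0. So $I$ arises from $K[b_1,\dots,b_{r-1},b+1]$ by adding a triangle-free set of $b-p$ edges inside parts of size $b+1$. The set $A$ is one more part of this size. Hence $G$ is of type~0 for the pattern $(b+1,b_1,\dots,b_r,1;\,p-e(A))$, which has length~$k$.

\medskip
\noindent\textbf{Case 2.} \emph{$|A|=b$, $e(A)=0$ and $1\le m'\le q$.}

Call a vertex $u\in I$ \emph{full} if $d(u)=M$. As $R=0$, all vertices of $\bigcup_{w}U_w$ are full, so there is a full vertex~$u$. Since $|I|-M=z<b$, no full vertex lies in an independent subset of $I$ of size~$b$.

We claim that $I$ is of type~2 for $\pi$. If it were of type~0, then $z=1$ and $u$ would be adjacent to all other vertices of~$I$. It would then lie in a part of size $b+1$ and meet $b$ added edges, whereas only $b-p$ were added.

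Suppose that $I$ is of type~1, say $I=K[b_1,\dots,b_{r-1}]\vee B$, where $B$ is triangle-free with $b+z$ vertices and $bz-p$ edges. All degrees within $B$ are at most $M-L=b$. The vertex $u$ lies in $B$, and its neighbours in $B$ form an independent set of size~$b$. Let $Z$ consist of the other $z$ vertices of $B$, so that $Z$ meets every edge of~$B$. If $Z$ contained an edge, then the degrees of its ends within $B$ would sum to at most $b+z$. Summing degrees over $Z$ would give
\[
e(B)\le(z-2)b+(b+z)-1=bz-s<bz-p.
\]
So $Z$ is independent and $B\subseteq K[b,z]$. Thus $I$ is of type~2, as claimed.

Let $B_1,\dots,B_r,Z$ be the parts of $I$ as a graph of type~2. Every full vertex lies in $Z$ and is adjacent to all $M$ vertices of $B_1\cup\dots\cup B_r$. So each of the $m'$ non-edges between $A$ and $I$ ends in a vertex of $Z$ that has lost no other edge. The set $A$ is independent of size $b$, and $p+m'\le s=b-z+1$. Hence $G$ is of type~2 for the pattern $(b_1,\dots,b_r,b,z;\,p+m')$, which has length~$k$.

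\medskip
In every case $G\in\cH^*(n,e)$, and Theorem~\ref{th:main} is proved.\hfill$\square$

\section{Concluding remarks}\label{sec:remarks}

\subsection{Related work}
Letting $n\to\infty$ in Theorem~\ref{th:main} gives Razborov's theorem~\cite{Raz}, so the argument above is also an elementary proof of that result. Ma, Wang and Zhu~\cite{MWZ} recently gave a new derivation of Reiher's clique density theorem~\cite{Rei} by induction on the clique size, taking the asymptotic result for triangles as the base case.

\subsection{Extensions}
Lov\'asz and Simonovits stated their conjecture for cliques of every order. For cliques on at least four vertices, the predicted minimum and a conjectured list of extremal graphs are given by Liu and Pikhurko~\cite{LP}. We prove nothing about that problem here. It would be interesting to know whether the interpolation in Section~\ref{sec:fractional} has an analogue for larger cliques.

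\begin{thebibliography}{99}

\bibitem{Bol} B.~Bollob\'as, \emph{On complete subgraphs of different orders}, Math. Proc. Camb. Phil. Soc. \textbf{79} (1976), 19--24.

\bibitem{Csi} P.~Csikv\'ari, \emph{Note on the smallest root of the independence polynomial}, Combin. Probab. Comput. \textbf{22} (2013), 1--8.

\bibitem{E55} P.~Erd\H{o}s, \emph{Some theorems on graphs}, Riveon Lematematika \textbf{9} (1955), 13--17.

\bibitem{E62} P.~Erd\H{o}s, \emph{On a theorem of Rademacher--Tur\'an}, Illinois J. Math. \textbf{6} (1962), 122--127.

\bibitem{Fis} D.~C. Fisher, \emph{Lower bounds on the number of triangles in a graph}, J. Graph Theory \textbf{13} (1989), 505--512.

\bibitem{FS} D.~C. Fisher and A.~E. Solow, \emph{Dependence polynomials}, Discrete Math. \textbf{82} (1990), 251--258.

\bibitem{GS} M.~Goldwurm and M.~Santini, \emph{Clique polynomials have a unique root of smallest modulus}, Inform. Process. Lett. \textbf{75} (2000), 127--132.

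\bibitem{Goo} A.~W. Goodman, \emph{On sets of acquaintances and strangers at any party}, Amer. Math. Monthly \textbf{66} (1959), 778--783.

\bibitem{LPS} H.~Liu, O.~Pikhurko and K.~Staden, \emph{The exact minimum number of triangles in graphs with given order and size}, Forum Math. Pi \textbf{8} (2020), e8; arXiv:1712.00633.

\bibitem{LP} X.~Liu and O.~Pikhurko, \emph{A note on extremal constructions for the Erd\H{o}s--Rademacher problem}, Combin. Probab. Comput. \textbf{34} (2025), 52--62.

\bibitem{LS76} L.~Lov\'asz and M.~Simonovits, \emph{On the number of complete subgraphs of a graph}, Proc. Fifth British Combinatorial Conference (Aberdeen, 1975), Utilitas Math., Winnipeg, 1976, 431--441.

\bibitem{LS83} L.~Lov\'asz and M.~Simonovits, \emph{On the number of complete subgraphs of a graph. II}, Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 459--495.

\bibitem{MWZ} J.~Ma, T.~Wang and T.~Zhu, \emph{On clique-to-clique densities}, arXiv:2606.31967 (2026).

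\bibitem{Man} W.~Mantel, \emph{Problem 28}, Wiskundige Opgaven \textbf{10} (1907), 60--61.

\bibitem{Nik} V.~Nikiforov, \emph{The number of cliques in graphs of given order and size}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1599--1618.

\bibitem{PR} O.~Pikhurko and A.~Razborov, \emph{Asymptotic structure of graphs with the minimum number of triangles}, Combin. Probab. Comput. \textbf{26} (2017), 138--160.

\bibitem{Raz} A.~Razborov, \emph{On the minimal density of triangles in graphs}, Combin. Probab. Comput. \textbf{17} (2008), 603--618.

\bibitem{Rei} C.~Reiher, \emph{The clique density theorem}, Ann. of Math. \textbf{184} (2016), 683--707.

\bibitem{SS} A.~D. Scott and A.~D. Sokal, \emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. \textbf{118} (2005), 1151--1261.

\bibitem{She} J.~B. Shearer, \emph{On a problem of Spencer}, Combinatorica \textbf{5} (1985), 241--245.

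\end{thebibliography}

\end{document}
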